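\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25truemm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\jmp}{\operatorname{jmp}}
\newcommand{\fin}{\operatorname{fin}}
\newcommand{\rf}{\operatorname{ref}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\Seed}{\operatorname{Seed}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\pr}{\operatorname{pr}}

\title{Tempered representations and branching rules without cancellation}
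\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a cancellation-free rule for the restriction to a maximal compact subgroup of every irreducible tempered representation, and of every standard module, of a connected linear semisimple Lie group.
The rule is the same in all types, and it uses only crystals and the finite graph of orbits of a symmetric subgroup on the flag variety.
Its main ingredient is a reduction algorithm which decomposes the lowest Hodge piece of any irreducible Harish-Chandra module with rational infinitesimal character.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Branching rules}
Let $(G,K)$ be a complex symmetric pair and $G_{\mathbb R}$ the corresponding real form.
An admissible representation $\pi$ of $G_{\mathbb R}$ has a decomposition
\[
\pi|_K\simeq\bigoplus_\mu V^K(\mu)^{m_{\pi,\mu}}
\]
with finite multiplicities.
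We call a branching rule \emph{cancellation-free} if it obtains $m_{\pi,\mu}$ by counting, with no subtraction.

For finite-dimensional $\pi$ and the pair $(GL_{2n},Sp_{2n})$, Watanabe \cite{Wa} found such a rule by iterating a reduction of tableaux; his paper also reviews the earlier rules of Littlewood, Sundaram and Kwon.
It led to a new proof of the Naito--Sagaki conjecture \cite{NSW}.
Fei \cite{Fe} gave polyhedral rules for several pairs, including $(E_6,F_4)$.

The present paper concerns infinite-dimensional $\pi$.
The basic ones are the irreducible tempered representations and the standard modules of the Langlands classification, which are induced from tempered representations.

Hecht and Schmid \cite{HS} proved Blattner's formula for the discrete series, an alternating sum of values of a partition function.
Willenbring and Zuckerman \cite{WZ} studied its signs, and Erickson \cite{Er} gave a sign-free expression in a Hermitian case.

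For a general tempered representation, one must also treat limits of discrete series, and restrict from $K$ to a possibly disconnected subgroup $K\cap M$.
Vogan's algorithm (see \cite{Tr}) does this with signs.

Paradan \cite{Pa}, for the discrete series, and Hochs, Song and Yu \cite{HSY}, for tempered representations, expressed the multiplicities as indices on reduced spaces.
The latter authors single out cancellation and disconnectedness as the obstacles to using the existing algorithms.

\subsection{Results}
We give a cancellation-free branching rule for all irreducible tempered representations and all standard modules.

The rule operates on \emph{parameters} $\gamma=(O,\eta,\lambda)$, where $O$ is a $K$-orbit on the flag variety, $\eta$ labels a line bundle on $O$, and $\lambda$ is a rational weight.
The \emph{reduction map} moves $\lambda$ along a broken line towards the origin.
When $\lambda$ crosses a root hyperplane, an explicit list of parameters on smaller orbits splits off, and each of them is reduced in turn.
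At the end of its line, a parameter gives one highest weight of $K$ or nothing.
The output is a multiset $\red(\gamma)$ of highest weights.

To a tempered representation or standard module $\pi$ we attach a multiset $\Seed$ of parameters.
It is read off from connected components of crystal graphs with some arrows deleted.
Our main result (Theorem \ref{thm: main}) says that
\[
m_{\pi,\mu}=\sum_{\gamma\in\Seed}\ \bigl(\text{number of occurrences of $\mu$ in $\red(\gamma\otimes t\nu)$, for $t\gg0$}\bigr).
\]
Here $\gamma\otimes t\nu$ is a translate of $\gamma$ by a multiple of a fixed dominant weight $\nu$, and only finitely many terms are nonzero.
For minimal principal series, this is a branching rule from $K$ to $M$.

\begin{ex}
Let $G_{\mathbb R}=SU(2,1)$, with both simple roots noncompact, and let $\pi$ be the limit of discrete series with parameter $\varpi_2$.
The seeds come from the weights $m\rho$ with $m\geq0$, and $m\alpha_1$, $m\alpha_2$ with $m\geq1$.
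Their reductions are, respectively,
\[
\{\varpi_2+m\rho\},\quad\{\varpi_2+m\alpha_1+b\alpha_2\mid0\leq b<m\},\quad\{\varpi_2+a\alpha_1+m\alpha_2\mid0\leq a<m\}.
\]
Thus each $\varpi_2+a\alpha_1+b\alpha_2$ with $a,b\geq0$ occurs once.
\end{ex}

\subsection{Lowest Hodge pieces}
Each parameter defines a coherent sheaf $\Omega_\gamma$ on the flag variety, and we prove that $\red(\gamma)$ lists the $K$-types of its space of sections.
For dominant $\lambda$, this space is the lowest piece of the Hodge filtration of the Harish-Chandra module attached to $\gamma$ (see \cite{Sa,DV1}).
So we also obtain a cancellation-free rule for the lowest Hodge piece of every irreducible Harish-Chandra module with rational infinitesimal character.
A finite-dimensional module equals its lowest piece.
For a general non-tempered irreducible module, we do not treat the higher pieces.

Deformation to a tempered parameter is the method of Adams, van Leeuwen, Trapa and Vogan \cite{ALTV} for signatures, and of Davis and Vilonen \cite{DV1,DV2} for Hodge filtrations.
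Their wall-crossing formulas contain signs and Lusztig--Vogan polynomials.
On the lowest piece, we replace these by an elementary recursion without signs.
Its rank one steps are analogues of the formulas in \cite{LV}.
The description of the end of the deformation (Lemma \ref{lem: final}) is close to \cite[Section 9]{DV2}, and the weight found there is Vogan's lowest $K$-type.

To pass from lowest pieces to whole representations, we expand Blattner's partition function in Demazure atoms (Theorem \ref{thm: atoms}).
This is an analogue of the nonsymmetric Cauchy identity \cite{La,vdK}.
Its coefficients come from a refinement of the monoid action on orbits studied in \cite{RS,Br}.

\subsection{Organization}
Section \ref{sect: comb} defines the combinatorial maps, and Section \ref{sect: main} states the main theorem.
Section \ref{sect: geom} introduces the sheaves $\Omega_\gamma$, and Section \ref{sect: red} decomposes their spaces of sections.
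The expansion in atoms is proved in Section \ref{sect: atoms} and applied to tempered representations in Section \ref{sect: temp}.

\subsection*{Notation}
We fix a simply connected complex semisimple group $G$ and an involution $\theta$.
The group $K=G^\theta$ is connected.
Every connected linear semisimple Lie group is a central quotient of some $G_{\mathbb R}$ obtained in this way.

Let $X$ be the flag variety, $T$ the abstract Cartan subgroup, $P$ the weight lattice, $\Phi^+$ the positive roots, $\{\alpha_i\}_{i\in I}$ the simple roots, and $W$ the Weyl group.
Put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$.
Borel subgroups, including a fixed $B_K\supset T_K$ in $K$, correspond to negative roots.
Thus $H^0(X,L_\lambda)$ has highest weight $\lambda$ if $\lambda$ is dominant, and $\omega_X=L_{-2\rho}$.
For $J\subseteq I$ we have the usual $\Phi_J$, $W_J$, $\rho_J$ and the projection $\pi_J:X\to X_J$.

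Collections of parameters are multisets, and maps are extended to multisets by taking unions.
We write $\fr(r)=r-\lfloor r\rfloor$.

\section{Preliminaries from combinatorics}\label{sect: comb}
In this section, we define all the maps which occur in the rule.

\subsection{Demazure characters and atoms}
Define operators on $\Z[P]$ by $D_if=(f-e^{-\alpha_i}s_if)/(1-e^{-\alpha_i})$.
For $\xi\in P$, let $\xi^+$ be its dominant conjugate.
A \emph{word for $\xi$} is a shortest sequence $(i_1,\dots,i_k)$ with $\xi=s_{i_1}\cdots s_{i_k}\xi^+$.
The \emph{Demazure character} and the \emph{atom} of $\xi$ are
\[
\kappa_\xi=D_{i_1}\cdots D_{i_k}e^{\xi^+},\qquad A_\xi=(D_{i_1}-1)\cdots(D_{i_k}-1)e^{\xi^+}.
\]
Each is $e^\xi$ plus terms which are higher in the dominance order.

Consider the crystal of Lakshmibai--Seshadri paths of shape $\xi^+$, and let $\iota(b)\in W\xi^+$ be the initial direction of $b$.
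Put $B_\xi=\{b\mid\iota(b)=\xi\}$ and $B_{\leq\xi}=\{b\mid\iota(b)\leq\xi\}$, using the Bruhat order.
By \cite{Li}, their characters are $A_\xi$ and $\kappa_\xi$, and if $\tilde e_ib\neq0$ then
\begin{equation}\label{eq: iota}
\iota(\tilde e_ib)\leq\iota(b),\quad\text{with equality unless $\varepsilon_i(b)=1$ and $\iota(b)_i<0$.}
\end{equation}

Let $\eta$ be dominant.
In a subset of the crystal, join $b$ to $\tilde e_ib$ whenever $\varepsilon_i(b)>\eta_i$, and call the connected components \emph{$\eta$-components}.

\begin{prop}[{\cite{LLM,Jo}}]\label{prop: LLM}
Each $\eta$-component $C$ of $B_{\leq\zeta}$ satisfies $e^\eta\operatorname{ch}C=\kappa_{\xi(C)}$, where $\xi(C)$ is the sum of $\eta$ and the lowest weight of $C$.
\end{prop}

\begin{lem}\label{lem: atom to key}
Suppose that $\zeta_i\geq0$ whenever $\eta_i=0$.
Then $e^\eta A_\zeta=\sum_C\kappa_{\xi(C)}$, where $C$ runs over the $\eta$-components of $B_\zeta$.
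\end{lem}

\begin{proof}
Let $b\in B_{\leq\zeta}$ with $\varepsilon_i(b)>\eta_i$.
Then $\varepsilon_i(b)\geq2$ or $\zeta_i\geq0$.
By \eqref{eq: iota}, we have $b\in B_\zeta$ if and only if $\tilde e_ib\in B_\zeta$.
So $B_\zeta$ is a union of $\eta$-components of $B_{\leq\zeta}$.
\end{proof}

Let $(f,g)$ be the constant term of $fg\prod_{\alpha>0}(1-e^\alpha)$.
Each $D_i$ is self-adjoint for this pairing.

\begin{lem}[{cf.\ \cite{vdK}}]\label{lem: dual}
We have $(\kappa_\xi,A_\zeta)=\delta_{\xi,-\zeta}$.
\end{lem}

\begin{proof}
The element $D_iA_\zeta$ is $A_\zeta+A_{s_i\zeta}$, $A_\zeta$ or $0$ as $\zeta_i$ is positive, zero or negative.
By self-adjointness, this reduces us to dominant $\xi$.
Since $(1,\kappa_{\xi'})=\delta_{\xi',0}$, Proposition \ref{prop: LLM} shows that $(e^\xi,\kappa_\zeta)$ counts the $b\in B_{\leq\zeta}$ of weight $-\xi$ with $\varepsilon_i(b)\leq\xi_i$ for all $i$.
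These conditions say that $b$ is the lowest element of the crystal and $\iota(b)=-\xi$.
M\"obius inversion in $\zeta$ gives the claim.
\end{proof}

\subsection{Orbits}
We recall standard facts from \cite{LV,RS}.
There are finitely many $K$-orbits $O$ on $X$.
A $\theta$-stable maximal torus fixing a point $x\in O$ gives an involution $\theta_O$ of $P$.
The stabilizer $K_x$ is an extension of $T^{\theta_O}$ by a unipotent group.
So the equivariant line bundles on $O$ are the $L_\eta$ with $\eta\in P/(1-\theta_O)P$.

A root $\beta$ is \emph{imaginary} if $\theta_O\beta=\beta$, \emph{real} if $\theta_O\beta=-\beta$, and \emph{complex} otherwise.
An imaginary root is \emph{compact} if $\theta$ fixes its root space, and \emph{noncompact} otherwise.
Let $\ell\simeq\mathbb P^1$ be the fiber of $\pi_i$ through $x$.
There are five types of $i\in I$.
\begin{itemize}
\item \emph{Complex ascent} ($\alpha_i$ complex, $\theta_O\alpha_i>0$): $\ell\setminus\{x\}$ lies in one orbit $s_i\times O$, with involution $s_i\theta_Os_i$.
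\item \emph{Complex descent} ($\alpha_i$ complex, $\theta_O\alpha_i<0$): $\ell\setminus O$ is one point. It lies in an orbit $s_i\times O$, with involution $s_i\theta_Os_i$.
\item \emph{Compact}: $\ell\subseteq O$.
\item \emph{Noncompact}: $\ell$ minus two points, one of which is $x$, lies in one orbit $\Cay_iO$, with involution $s_i\theta_O$.
\item \emph{Real}: $\ell\setminus O$ is two points. They lie in the orbits $O'$ with $\Cay_iO'=O$.
\end{itemize}
Complex ascents and noncompact indices are called \emph{ascents}; they raise the dimension by one.
Let $J_O$ and $I_O$ be the sets of real and of imaginary indices.

\begin{lem}\label{lem: extreme}\hfill
\begin{enumerate}
\item Suppose that $O$ has no complex descent, and put $J=J_O$.
Then the real roots form $\Phi_J$, the orbit $\pi_J(O)$ is closed, and $\overline O=\pi_J^{-1}\pi_J(O)$.
Each orbit $O'\neq O$ in $\overline O$ has an ascent in $J$, and $\theta_{O'}=w\theta_O$ for some $w\in W_J$ of order two.
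\item Suppose that $O$ has no complex ascent.
Then $\theta_O$ fixes $\Phi_{I_O}$ pointwise and makes all other positive roots negative, and $O$ is closed in $\pi_{I_O}^{-1}\pi_{I_O}(O)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The involution $\theta_O$ is $-1$ on $\Phi_J$ and sends the other simple roots into $\Phi^+\setminus\Phi_J$.
So it preserves that set, and the parabolic subgroup $\pi_J(x)$ is $\theta$-stable.
Hence its orbit is closed, and the involutions in the fiber have the form $w\theta_O$ with $w\in W_J$ and $w^2=1$.
If $w=1$, the Borel subgroup of the Levi factor is opposite to its image under $\theta$, so the orbit is the open one.
An orbit with no ascent in $J$ has closure saturated under $\pi_J$, so it is also the open one.

(2) The first claim follows in the same way with $-\theta_O$.
The second holds because the Borel subgroup of the Levi factor is $\theta$-stable.
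\end{proof}

\subsection{Parameters}
\begin{defi}
A \emph{parameter} is a triple $\gamma=(O,\eta,\lambda)$, where $O$ is an orbit, $\eta\in P/(1-\theta_O)P$, $\lambda\in P_\Q$, and $\theta_O(\lambda-\eta)=-(\lambda-\eta)$.
\end{defi}

Note that $\langle\lambda,\beta^\vee\rangle=\langle\eta,\beta^\vee\rangle\in\Z$ for imaginary $\beta$.
We use the following operations:
\begin{align*}
\gamma\otimes\xi&=(O,\eta+\xi,\lambda+\xi)&&\text{for }\xi\in P,\\
\gamma+\nu&=(O,\eta,\lambda+\nu)&&\text{for }\nu\in P_\Q\text{ with }\theta_O\nu=-\nu,\\
s_i\gamma&=(s_i\times O,s_i\eta,s_i\lambda)&&\text{for complex }i,\\
\gamma^i&=(O,\eta-\lceil\lambda_i\rceil\alpha_i,s_i\lambda)&&\text{if $\lambda_i\in\Z$ or $i$ is real.}
\end{align*}
For noncompact $i$, let $\Cay_i(\gamma)$ be the set of the distinct parameters among $(\Cay_iO,\eta,s_i\lambda)$ and $(\Cay_iO,\eta-\alpha_i,s_i\lambda)$.
For real $i$, put $r_i=(\lambda_i-\eta_i)/2$, which is well defined modulo $\Z$.

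\begin{defi}
The \emph{reflection map} is
\[
\rf_i(\gamma)=\begin{cases}
\{s_i\gamma\}&\text{if $i$ is a complex ascent and $\lambda_i\notin\Z$},\\
\{s_i\gamma,\gamma^i\}&\text{if $i$ is a complex ascent and $\lambda_i\in\Z$},\\
\Cay_i(\gamma)\sqcup\{\gamma^i\}&\text{if $i$ is noncompact},\\
\{\gamma^i\}&\text{if $i$ is real and $0<\fr(r_i)\leq1/2$},\\
\emptyset&\text{otherwise}.
\end{cases}
\]
If $\lambda=0$, then $\gamma^i=\gamma$, and we let $\rf_i^*(\gamma)$ be the symmetric difference of $\rf_i(\gamma)$ and $\{\gamma\}$.
\end{defi}

\subsection{Jump map}
A parameter is \emph{simple} if $\langle\lambda,\beta^\vee\rangle\in\Z$ for at most one positive real root $\beta$.

\begin{defi}
For simple $\gamma$, define $\jmp(\gamma)$ recursively.
\begin{enumerate}
\item[(J1)] If $O$ has a complex descent, choose one, say $i$, and put $\delta=s_i\gamma$. Then
\[
\jmp(\gamma)=(\rf_i(\delta)\setminus\{\gamma\})\sqcup\rf_i(\jmp(\delta)).
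\]
\end{enumerate}
In the other cases, $O$ has no complex descent.
\begin{enumerate}
\item[(J2)] If no root $\beta$ as above exists, then $\jmp(\gamma)=\emptyset$.
\item[(J3)] Let $\beta=\alpha_j$ be simple. If $r_j\notin\Z$, then $\jmp(\gamma)=\emptyset$. Otherwise, choose the representative $\eta$ so that $\eta_j=\lambda_j$, and put $\jmp(\gamma)=\{(O',\eta,\lambda)\mid\Cay_jO'=O\}$.
\item[(J4)] If $\beta$ is not simple, choose $j\in J_O$ with $\beta_j>0$, and put $\jmp(\gamma)=s_j\jmp(\rf_j(\gamma))$.
\end{enumerate}
\end{defi}

The recursion ends, because (J1) lowers $\dim O$ and (J4) replaces $\beta$ by the lower root $s_j\beta$.
The proof of Proposition \ref{prop: jump} shows that $s_j$ is defined in (J4) and that the choices do not matter.
The members of $\jmp(\gamma)$ have the same $\lambda$ as $\gamma$ and lie on orbits of smaller dimension.
By induction, $\jmp(\gamma)$ is empty unless $\langle\lambda,\beta^\vee\rangle\in\Z$ for some $\beta>0$ with $\theta_O\beta<0$.

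\subsection{Reduction map}
Put $\tau=\rho/2h$, where $h$ is the largest Coxeter number of a simple factor of $G$.
Then $0<\langle\tau,\beta^\vee\rangle<1/2$ for all $\beta>0$.
A parameter is \emph{admissible} if $\lambda+\tau$ is regular dominant.
Given $O$, write $\bar\xi=(\xi+\theta_O\xi)/2$ and $\check\xi=(\xi-\theta_O\xi)/2$.

Let $\gamma$ be admissible.
A \emph{route} for $\gamma$ keeps $O$ and $\eta$ fixed and moves the third entry along the broken line
\[
\lambda\ \longrightarrow\ \lambda-\check\psi\ \longrightarrow\ \bar\lambda-\check\tau.
\]
Here $\psi\in P_\Q$ is regular dominant, the middle point is admissible, and all points after the initial one are simple.
A small generic $\psi$ has these properties: real roots decrease strictly along the line, none is integral at its end, and the non-simple locus has codimension at least two.
If $O$ has a complex descent, we cut the route off at its first point where $\lambda_i\leq0$ for some complex descent $i$.
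This may be the initial point.

Suppose that $O$ has no complex descent, and put $J=J_O$.
Choose a $B_K$-fixed point of $\overline O$.
It defines a map $\operatorname{res}$ from $P_\Q$ to the rational weights of $T_K$.
Put
\[
\mu(\gamma)=\operatorname{res}(\bar\lambda+\rho-\rho_J)-\sum\beta,
\]
where $\beta$ runs over the positive roots of $K$ outside $\operatorname{res}(\Phi_J)$.
Let $\fin(\gamma)=\{\mu(\gamma)\}$ if $\eta_j$ is odd for all $j\in J$ and $\mu(\gamma)$ is dominant.
In all other cases, including when $O$ has a complex descent, let $\fin(\gamma)=\emptyset$.

\begin{defi}
The \emph{reduction map} is defined on admissible parameters by
\[
\red(\gamma)=\fin(\gamma)\sqcup\bigsqcup_\delta\red(\jmp(\delta)),
\]
where $\delta$ runs over the points of a route for $\gamma$ other than the initial one.
\end{defi}

\begin{lem}\label{lem: route}
The multiset $\red(\gamma)$ is defined and finite.
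If $O$ has a complex descent, then the route is cut off at an admissible point.
\end{lem}

\begin{proof}
Put $\varphi=\lambda-\check\psi+\tau$.
On the second segment, $\lambda+\tau$ moves from $\varphi$ to $\bar\varphi$.
If $i$ is not a complex descent, then $\bar\varphi_i\geq0$, so the $i$-th coordinate is positive before the end.
If complex descents exist, then $\bar\varphi$ is not regular dominant.
Indeed, a $\theta_O$-fixed weight cannot pair positively with both $\alpha_i^\vee$ and $-\theta_O\alpha_i^\vee$.
The same argument shows that $\bar\varphi_i\leq0$ for some complex descent $i$, since otherwise $\bar\varphi$ would be dominant with $0<\bar\varphi_i=\langle\bar\varphi,\theta_O\alpha_i^\vee\rangle\leq0$.
So the route is cut off before its end, while $\lambda+\tau$ is still regular dominant.
If there is no complex descent, the end point has no jump by (J2).
Hence all jumps occur at admissible points.
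They are finite in number, since each $\beta>0$ with $\theta_O\beta<0$ decreases strictly along the route.
Now use induction on $\dim O$.
\end{proof}

\begin{ex}
Let $(G,K)=(SL_3,SO_3)$, and write weights as $(\lambda_1,\lambda_2)$.
The orbits are the open orbit $O$, two orbits $O_j$ with $\Cay_jO_j=O$, and the closed orbit $C$.
Take $\gamma=(O,(2,2),(2,2))$ and a route just on the side $\lambda_1>\lambda_2$ of the diagonal.
There are three nonempty jumps.
\begin{itemize}
\item At $\lambda_1+\lambda_2=1$, rules (J4) and (J3) give $(C,(1,0),\lambda)$, which reduces to spin $2$.
\item At $\lambda_2=0$, rule (J3) gives a parameter on $O_2$. Its route is cut off at $\lambda=0$, where (J1) gives $(C,0,0)$. This reduces to spin $1$.
\item At $\lambda_1=0$, we get a parameter on $O_1$ whose route is cut off at once.
\end{itemize}
Also $\fin(\gamma)=\emptyset$.
This is the decomposition $8=5+3$ of the adjoint module.
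\end{ex}

\subsection{Seeds}\label{subsect: seeds}
\begin{defi}
A \emph{basic datum} is a pair $(O,\eta)$ with $\eta\in P$, such that $O$ has no complex ascent, $\eta_i\geq0$ for all $i\in I_O$, and the set $\Sigma=\{i\in I_O\mid\eta_i=0\}$ consists of noncompact indices, no two of which are adjacent.
\end{defi}

Fix a basic datum and a point $x\in O$.
The roots in $\Phi_{I_O}$ define a $\theta$-stable simply connected subgroup $G_0$.
The point $x$ gives a closed orbit $O_0$ on the flag variety of $G_0$, for which all roots are imaginary.
In this subsection, words, crystals and dominant conjugates refer to $G_0$.
Put $Q_0^+=\sum_{i\in I_O}\Z_{\geq0}\alpha_i$, and do the following for each $\zeta\in Q_0^+$.
\begin{enumerate}
\item[(S1)] Take a word $(j_1,\dots,j_l)$ for $-\zeta$.
Working in $G_0$, let $n(\zeta)$ be the number of members of $\rf^*_{j_l}\cdots\rf^*_{j_1}(O_0,0,0)$ whose second entry is the class of $(-\zeta)^+$.
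\item[(S2)] Put $\Sigma_\zeta=\{j\in\Sigma\mid\zeta_j<0\}$ and $\zeta'=(\prod_{j\in\Sigma_\zeta}s_j)\zeta$.
Let $\Gamma_\zeta$ be obtained from $(O,0,0)$ by applying $\Cay_j$ for all $j\in\Sigma_\zeta$.
This is possible because the corresponding root subgroups $SL_2$ commute.
\item[(S3)] For each $\eta$-component $C$ of $B_{\zeta'}$, take a word $(i_1,\dots,i_k)$ for $\xi=\xi(C)\in\eta+\Z\Phi_{I_O}$.
Record $n(\zeta)$ copies of $\gamma\otimes\xi^+$ for each $\gamma\in\rf_{i_k}\cdots\rf_{i_1}(\Gamma_\zeta)$.
\end{enumerate}
The recorded parameters form the multiset $\Seed(O,\eta)$.

\section{Main result}\label{sect: main}
\subsection{Statement}
For a basic datum $(O,\eta)$, let $N_O$ be the normal bundle of $O$, and put
\begin{equation}\label{eq: St}
\St(O,\eta)=\sum_{k,j\geq0}(-1)^jH^j(O,\omega_O\otimes L_{\eta+\rho}\otimes S^kN_O).
\end{equation}
We will see in Section \ref{sect: temp} that each $K$-type has finite multiplicity in this sum.

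Let $\pi$ be an irreducible tempered representation of $G_{\mathbb R}$ or a standard module.
By Knapp and Zuckerman \cite{KZ} and induction in stages, $\pi$ is induced from a cuspidal parabolic subgroup $MAN$ and a representation $\sigma$ of $M$, twisted by a character of $A$.
Here $\sigma$ is a discrete series, or a limit of discrete series whose parameter is orthogonal to no compact root.
Blattner's formula for $\sigma$ and Frobenius reciprocity give
\[
\pi|_K=\St(O,\eta)
\]
(see \cite[Chapters V and XI]{KV}).
The orbit $O$ is that of a Borel subgroup of the complexification of $MAN$ corresponding to the chamber of $\sigma$.
The weight $\eta$ restricts to the Harish-Chandra parameter of $\sigma$, and its class modulo $(1-\theta_O)P$ records the character of the compact Cartan subgroup of $M$.
The pair $(O,\eta)$ is a basic datum, because the sum of two adjacent noncompact simple roots is a compact root.

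The sheaves $\Omega_\gamma$ below are defined in \eqref{eq: Omega}.
We write $\red(\gamma)[\mu]$ for the number of occurrences of $\mu$ in $\red(\gamma)$.

\begin{thm}\label{thm: main}\hfill
\begin{enumerate}
\item For every admissible parameter $\gamma$,
\[
H^0(X,\Omega_\gamma)\simeq\bigoplus_{\mu\in\red(\gamma)}V^K(\mu).
\]
In particular, $\red(\gamma)$ does not depend on the routes.
\item Let $(O,\eta)$ be a basic datum, and put $\nu=2(\rho-\theta_O\rho)$.
Then
\[
[\St(O,\eta):V^K(\mu)]=\sum_{\gamma\in\Seed(O,\eta)}\ \lim_{t\to\infty}\red(\gamma\otimes t\nu)[\mu].
\]
Each sequence on the right is defined for large integers $t$, is nondecreasing, and is eventually constant.
Only finitely many of the limits are nonzero.
\end{enumerate}
\end{thm}

\subsection{Outline of the proof}
The reflection map describes the action of twisted Demazure operators on the sheaves $\Omega_\gamma$ (Corollary \ref{cor: ref}).
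From this we deduce that the jump map describes how $\Omega_\gamma$ changes under deformation (Proposition \ref{prop: jump}).
Evaluating the end of a route then proves the first assertion.

For the second, we show that the $n(\zeta)$ are the coefficients of the symmetric algebra of $N_O$ in the basis of atoms (Theorem \ref{thm: atoms}).
Lemma \ref{lem: atom to key} converts the atoms into Demazure characters, and Corollary \ref{cor: ref} converts these into the sheaves of the seeds.

\section{Preliminaries from geometry}\label{sect: geom}
Identities between classes $[\cF]$ are in the Grothendieck group of $K$-equivariant coherent sheaves on $X$.
We write $\chi(\cF)=\sum_j(-1)^jH^j(X,\cF)$.

\subsection{The sheaves $\Omega_\gamma$}
For each orbit $O$, fix an equivariant resolution $f:Z\to\overline O$ such that $\partial Z=Z\setminus O$ is a simple normal crossing divisor.
We take $f$ to be an isomorphism where $\overline O$ and its boundary are already smooth.
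If $\theta_O\nu=-\nu$, then $L_{N\nu}$ has a nonzero invariant section over $O$ for some $N>0$.
Let $\dv\nu$ be $1/N$ times its divisor on $Z$.
It is linear in $\nu$.
We call $\nu$ \emph{outward} if $\dv\nu$ is positive along every component of $\partial Z$.

\begin{lem}\label{lem: sections}\hfill
\begin{enumerate}
\item If $\psi$ is regular dominant, then the invariant section for $\check\psi$ extends to $\overline O$ and vanishes on its boundary.
In particular, $\check\psi$ is outward.
\item Let $\nu\in P$ be dominant with $\theta_O\nu=-\nu$, and put $J=\{i\mid\nu_i=0\}$.
Then $\pi_J(O)$ is open and affine, and it is the nonvanishing locus of an invariant section of $L_{2\nu}$ on $X_J$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is \cite[Lemma 3.5.2]{BB}.
In the second, the parabolic subgroups in $\pi_J(O)$ are opposite to their images under $\theta$.
Any such subgroup has an open $K$-orbit and a reductive stabilizer, so these subgroups form one affine orbit.
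The pairing of the irreducible module of highest weight $\nu$ with its dual gives a section on the variety of pairs of parabolic subgroups, which is nonzero exactly at the opposite pairs.
Pull it back along $y\mapsto(y,\theta y)$.
\end{proof}

For $\gamma=(O,\eta,\lambda)$, put $\Delta=\dv(\lambda-\eta)$ and
\begin{equation}\label{eq: Omega}
\Omega_\gamma=f_*\bigl(\omega_Z\otimes L_{\eta+\rho}(\lceil\Delta\rceil)\bigr),\qquad
\Omega^+_\gamma=f_*\bigl(\omega_Z\otimes L_{\eta+\rho}(\lfloor\Delta\rfloor+\partial Z)\bigr).
\end{equation}
These do not depend on the representative $\eta$, and $\Omega_{\gamma\otimes\xi}=\Omega_\gamma\otimes L_\xi$.
For outward $\nu$ and small $\epsilon>0$,
\begin{equation}\label{eq: sides}
\Omega_{\gamma-\epsilon\nu}=\Omega_\gamma,\qquad\Omega_{\gamma+\epsilon\nu}=\Omega^+_\gamma.
\end{equation}

\begin{lem}\label{lem: indep}
For fixed $\lambda$, the classes $[\Omega_\gamma]$ are linearly independent.
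Their nonzero restrictions to any $K$-stable open subset of $X$ are also linearly independent.
\end{lem}

\begin{proof}
In a relation, choose a maximal orbit $O$ which occurs, and restrict to $O$ in the derived sense.
Then $[\Omega_{(O,\eta,\lambda)}]$ becomes $[\omega_O]e^{\eta+\rho}\prod(1-e^{-\alpha})$ in the group ring of $P/(1-\theta_O)P$, where $\alpha$ runs over the weights of $N_O$.
These are roots $\alpha>0$ with $\theta_O\alpha>0$, so they have infinite order in that group.
Hence the product is not a zero divisor.
\end{proof}

\subsection{Direct images}
We use the following theorem of Koll\'ar \cite[Theorem 2.6]{Ko} and Saito \cite{Sa}.
Let $g:V\to V'$ be a surjective projective morphism with $V$ smooth, and suppose that $g$ is smooth of relative dimension $d$ over a smooth dense open set $U$.
Let $V''\to V'$ be a resolution in which $U$ has normal crossing complement.
Then $R^jg_*\omega_V$ is the direct image of the tensor product of $\omega_{V''}$ with the upper canonical extension of the Hodge bundle $\mathcal H^{d,j}$.

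\begin{prop}\label{prop: KS}
Let $g:V\to X$ be an equivariant morphism from a smooth connected projective $K$-variety, and $O$ the dense orbit of $g(V)$.
Let $M$ be an equivariant line bundle on $V$, and $\Delta$ a $K$-stable $\Q$-divisor with simple normal crossing support.
Suppose that $M^N(N\Delta)\simeq g^*L_{N(\lambda+\rho)}$ equivariantly for some $N>0$.
Then each $R^jg_*(\omega_V\otimes M(\lceil\Delta\rceil))$ is a direct sum of sheaves $\Omega_{(O,\eta,\lambda)}$.
In particular, it is determined by its restriction to $O$.
\end{prop}

\begin{proof}
Pull everything back to the $T$-torsor $\hat X\to X$, on which all $L_\xi$ are trivial.
The given isomorphism then defines a cyclic cover of degree $N$ of the pull-back of $V$.
The group $K\times T$ acts on this cover, with $T$ acting on $\hat X$ through $t\mapsto t^N$.
Let $\tilde g:\tilde V\to\hat X$ be the map from an equivariant resolution of the cover.
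By \cite[Section 3]{EV}, the pull-back of our sheaf is an eigensheaf of $R^j\tilde g_*\omega_{\tilde V}$, up to a character of $T$.

The preimage $\hat O$ of $O$ is a single orbit of the connected group $K\times T$.
So $\tilde g$ is smooth over $\hat O$, and its variation of Hodge structure comes from a representation of the component group of the stabilizer on a constant Hodge structure.
The stabilizer is an extension of a diagonalizable group by a unipotent group, so its component group is abelian.
Thus $\mathcal H^{d,j}$ is an equivariant direct sum of flat line bundles of finite order.
A summand of our eigensheaf descends to a bundle $\omega_O\otimes L_{\eta+\rho}$ on $O$.
Its flat sections are the roots of the invariant section of a power of $L_{\eta-\lambda}$, so $(O,\eta,\lambda)$ is a parameter.
The upper canonical extension of this summand is the one obtained by rounding up $\dv(\lambda-\eta)$, as in \eqref{eq: Omega}.
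\end{proof}

\begin{cor}\label{cor: span}\hfill
\begin{enumerate}
\item The higher direct images of the line bundles in \eqref{eq: Omega} vanish.
If $\lambda+\rho$ is regular dominant, then $H^j(X,\Omega_\gamma)=0$ for $j>0$.
\item $[\Omega^+_\gamma]-[\Omega_\gamma]$ is an integer combination of classes $[\Omega_{(O',\eta',\lambda)}]$ with $O'\subseteq\overline O\setminus O$.
\end{enumerate}
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop: KS}, \eqref{eq: sides} and the Kawamata--Viehweg vanishing theorem.
For the second, let $E$ be the sum of the components of $\partial Z$ along which $\Delta$ is integral, so that $\lfloor\Delta\rfloor+\partial Z=\lceil\Delta\rceil+E$.
By residues, $\omega_Z(E)/\omega_Z$ is filtered by the canonical sheaves of the intersections of components of $E$.
Apply Proposition \ref{prop: KS} to the connected components of these intersections.
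\end{proof}

\subsection{Demazure operators}
Fix $i\in I$.
Let $Y=X\times_{X_i}X$, with projections $\pr_1,\pr_2$ and diagonal $\Gamma$.
Then
\begin{equation}\label{eq: Y}
\pr_1^*L_\xi\simeq\pr_2^*L_{s_i\xi}(\xi_i\Gamma).
\end{equation}
For $m\in\Z$, put $D_{i,m}[\cF]=[R\pr_{2*}(\pr_1^*\cF(-m\Gamma))]$.
Restriction to $\Gamma$ gives
\begin{equation}\label{eq: step}
D_{i,m}[\cF]=D_{i,m+1}[\cF]+[\cF\otimes L_{-m\alpha_i}].
\end{equation}
The operator $D_{i,0}=\pi_i^*R\pi_{i*}$ extends $D_i$, and we denote it by the same symbol.
Thus $D_{i,1}=D_i-1$ and $\chi\circ D_i=\chi$.

\begin{prop}\label{prop: rank one}
Let $m=\lfloor\lambda_i\rfloor+1$.
Then $D_{i,m}[\Omega_\gamma]$ equals
\begin{enumerate}
\item $[\Omega_{s_i\gamma}]$, if $i$ is a complex ascent;
\item $\sum_{\delta\in\Cay_i(\gamma)}[\Omega_\delta]$, if $i$ is noncompact;
\item $-[\Omega_{\gamma^i}]$, if $i$ is compact, or a complex descent with $\lambda_i\in\Z$, or real with $r_i\in\Z$;
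\item $[\Omega_{\gamma^i}]$, if $i$ is real and $0<\fr(r_i)<1/2$;
\item $0$ in the remaining cases, and then all the direct image sheaves vanish.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V=Z\times_XY$, formed using $\pr_1$ and mapped to $X$ by $\pr_2$.
Put $M=\pr_1^*L_{\eta+\rho}\otimes\pr_2^*L_{\alpha_i}$ and $\Delta'=\Delta-(\lambda_i+1)\Gamma$.
By \eqref{eq: Y}, these satisfy the hypothesis of Proposition \ref{prop: KS} for $s_i\lambda$.
Since $\omega_{V/Z}=\pr_2^*L_{-\alpha_i}$, the direct image of $\omega_V\otimes M(\lceil\Delta'\rceil)$ represents $D_{i,m}[\Omega_\gamma]$.
So it suffices to compute over the dense orbit of the image.

Suppose that $i$ is an ascent.
Off $\Gamma$ we have $M=\pr_2^*L_{s_i\eta+\rho}$.
For a complex ascent, the map is an isomorphism over $s_i\times O$, which gives (1).
For noncompact $i$, the preimage of $O'=\Cay_iO$ is a homogeneous finite cover, whose stabilizer has image $T^{\theta_O}\cap\ker\alpha_i$ in $T$.
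The characters of $T^{\theta_{O'}}$ which are trivial on this subgroup form the group $((1-\theta_O)P+\Z\alpha_i)/(1-\theta_{O'})P$.
It is generated by $\alpha_i$, and $2\alpha_i=(1-\theta_{O'})\alpha_i$.
This gives (2).

Otherwise the dense orbit is $O$, and the fiber over $x\in O$ is $\ell$.
We need the cohomology of $\Omega_\gamma|_\ell(-mx)$.
For a complex descent, $\Delta$ has coefficient $\lambda_i-\eta_i$ at the point $\ell\setminus O$.
For real $i$, it has coefficient $r_i$ at each of the two points of $\ell\setminus O$, by invariance under $SO_2\subset SL_2$.
Hence the degree of $\Omega_\gamma|_\ell(-mx)$ is
\[
-2,\qquad\lceil\lambda_i\rceil-\lfloor\lambda_i\rfloor-2,\qquad\fr(2r_i)+2(\lceil r_i\rceil-r_i)-2
\]
for $i$ compact, a complex descent, and real, respectively.
This is $-2$ in case (3), $0$ in case (4), and $-1$ in case (5).
In degree $0$, the line $H^0$ is the fiber of $\Omega_\gamma\otimes L_{-m\alpha_i}$ at $x$.
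In degree $-2$, the line $H^1$ is the fiber of $\Omega_\gamma\otimes L_{-(m-1)\alpha_i}$ at $x$.
In both cases the twist is $-\lceil\lambda_i\rceil\alpha_i$.
\end{proof}

\begin{cor}\label{cor: ref}
We have $D_{i,\lceil\lambda_i\rceil}[\Omega_\gamma]=\sum_{\delta\in\rf_i(\gamma)}[\Omega_\delta]$.
\end{cor}

\begin{proof}
If $\lambda_i\notin\Z$, this is Proposition \ref{prop: rank one}.
If $\lambda_i\in\Z$, then \eqref{eq: step} adds the term $[\Omega_{\gamma^i}]$.
\end{proof}

\section{Sections of $\Omega_\gamma$}\label{sect: red}
In this section, we prove Theorem \ref{thm: main} (1).

\subsection{Jumps}
\begin{prop}\label{prop: jump}
If $\gamma$ is simple, then $[\Omega^+_\gamma]-[\Omega_\gamma]=\sum_{\delta\in\jmp(\gamma)}[\Omega_\delta]$.
\end{prop}

\begin{proof}
We follow the recursion.
Put $\nu=\check\rho$, and let $\epsilon>0$ be small.

Consider (J1).
We have $\nu_i>0$.
Form the variety $V$ of the last proof for the orbit of $\delta=s_i\gamma$.
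It maps birationally to $\overline O$.
By dimension, the preimage in $V$ of the boundary of the resolution for $\delta$ maps into $\overline O\setminus O$.
By \eqref{eq: Y}, the invariant section for $\nu$ has divisor $\dv(s_i\nu)+\nu_i\Gamma$ on $V$.
So Lemma \ref{lem: sections} (1) shows that $s_i\nu$ is outward for $\delta$.
The $i$-th coordinate of $\delta+\epsilon s_i\nu$ is slightly less than $-\lambda_i$.
Corollary \ref{cor: ref} and \eqref{eq: sides} therefore give
\[
[\Omega^+_\gamma]=[\Omega_{s_i(\delta+\epsilon s_i\nu)}]=D_{i,\lceil-\lambda_i\rceil}[\Omega^+_\delta].
\]
Expand $[\Omega^+_\delta]$ by induction and apply Corollary \ref{cor: ref} to each term.

Now suppose that $O$ has no complex descent, and put $J=J_O$.
By Corollary \ref{cor: span}, we can write
\begin{equation}\label{eq: expand}
[\Omega^+_\gamma]-[\Omega_\gamma]=\sum a_{\gamma'}[\Omega_{\gamma'}],\qquad\gamma'=(O',\eta',\lambda),\quad O'\subseteq\overline O\setminus O.
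\end{equation}
By Lemma \ref{lem: extreme}, $\theta_{O'}=w\theta_O$, where $w$ is a nonempty product of reflections in orthogonal roots of $\Phi_J$.
These roots are imaginary for $O'$, hence integral on $\lambda$.
So the sum is empty in case (J2), and in the other cases $\theta_{O'}=s_\beta\theta_O$.

Consider (J3).
The only $k\in J$ with $\theta_{O'}\alpha_k>0$ is $j$.
So $j$ is an ascent of $O'$, and $\Cay_jO'=O$.
By Lemma \ref{lem: indep}, we may compute the $a_{\gamma'}$ on $\pi_j^{-1}\pi_j(O)$, where the boundary is the smooth divisor formed by these $O'$.
There, $\Omega^+_\gamma/\Omega_\gamma$ is zero if $r_j\notin\Z$.
If $r_j=0$, it is $\bigoplus_{O'}\omega_{O'}\otimes L_{\eta+\rho}$ by the residue map.

Consider (J4).
Here $\lambda_j\notin\Z$.
The root $\theta_{O'}\alpha_j=-s_\beta\alpha_j$ is positive and different from $\alpha_j$, so $j$ is a complex ascent of every $O'$.
Hence $D=D_{j,\lceil\lambda_j\rceil}$ sends the right side of \eqref{eq: expand} to $\sum a_{\gamma'}[\Omega_{s_j\gamma'}]$.
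Since $r_j\notin\frac12\Z$, the case distinction for $\rf_j$ is the same at $\gamma$ and at $\gamma+\epsilon\nu$.
If $\rf_j(\gamma)=\emptyset$, then $D$ kills the left side, and all $a_{\gamma'}$ vanish by Lemma \ref{lem: indep}.
If $\rf_j(\gamma)=\{\delta\}$, then $D$ sends the left side to $[\Omega_{\delta+\epsilon s_j\nu}]-[\Om_\delta]$, where we abbreviate $\Om_\delta=\Omega_\delta$.

We claim that $[\Omega_{\delta+\epsilon s_j\nu}]=[\Omega^+_\delta]$.
The only positive real root which is integral at $\delta$ is $s_j\beta$, and it pairs positively with both $\nu$ and $s_j\nu$.
So $\delta+\epsilon\nu$ and $\delta+\epsilon s_j\nu$ lie in a convex open set where no real root is integral.
On this set $[\Omega^+]=[\Omega]$, by (J2).
Now $[\Omega]$ is constant on the chambers cut out by the hyperplanes where a coefficient of $\Delta$ is integral.
By \eqref{eq: sides}, its values on the two sides of a wall are $[\Omega]$ and $[\Omega^+]$, and its value at any point is that of an adjacent chamber.
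So it is constant on our set, and the claim follows.

By induction and Lemma \ref{lem: indep}, $a_{\gamma'}$ is the multiplicity of $s_j\gamma'$ in $\jmp(\delta)$, and every member of $\jmp(\delta)$ has this form.
This proves (J4).
\end{proof}

\subsection{The end of a route}
\begin{lem}\label{lem: final}
Let $\gamma$ be admissible, and let $\delta$ be the last point of a route for $\gamma$.
Then $\chi(\Omega_\delta)=\sum_{\mu\in\fin(\gamma)}V^K(\mu)$.
\end{lem}

\begin{proof}
Suppose that $O$ has a complex descent.
By Lemma \ref{lem: route}, the $i$-th coordinate of $\delta$ lies in $(-1,0]$ for some complex descent $i$.
Proposition \ref{prop: rank one} (1) gives $[\Omega_\delta]=(D_i-1)[\Omega_{s_i\delta}]$, so $\chi(\Omega_\delta)=0$.

Otherwise, put $J=J_O$ and $\Omega=\Omega_{(O,\eta,\bar\lambda)}$.
On the segment from $\bar\lambda$ to $\bar\lambda-\check\tau$, no real root is integral after the initial point.
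So $[\Omega_\delta]=[\Omega]$ by \eqref{eq: sides} and (J2).
For $j\in J$ we have $\bar\lambda_j=0$ and $r_j=-\eta_j/2$.
If some $\eta_j$ is even, then $D_j[\Omega]=0$ by Corollary \ref{cor: ref}, so $\chi(\Omega)=0$.

Suppose that all these $\eta_j$ are odd.
Proposition \ref{prop: rank one} (5) gives $\Omega\simeq\pi_j^*\pi_{j*}\Omega$ for each $j\in J$.
The locus in the smooth variety $\overline O$ where $\Omega$ is not invertible is thus a proper $K$-stable subset which is saturated under $\pi_J$.
So it is empty.
Hence $\Omega$ is the pull-back of a line bundle $E$ on the flag variety $\pi_J(O)$ of $K$.

By Lemma \ref{lem: extreme}, each boundary divisor of $\overline O$ is the closure of an orbit $O'$ with $\Cay_jO'=O$ for some $j\in J$.
Along it, $\Delta$ has coefficient in $\frac12+\Z$ and $\dv\rho_J$ has coefficient $\frac12$.
So $\lceil\Delta\rceil=\Delta+\dv\rho_J$ in codimension one on $\overline O$.
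Since $\omega_{\overline O}=\pi_J^*\omega_{\pi_J(O)}\otimes L_{-2\rho_J}$, we obtain
\[
E=\omega_{\pi_J(O)}\otimes L_{\bar\lambda+\rho-\rho_J}
\]
in the equivariant Picard group tensored with $\Q$.
That Picard group is torsion-free, because parabolic subgroups of $K$ are connected.
So $E$ has weight $\mu(\gamma)$.
Finally, $\bar\lambda+\bar\tau$ is dominant, so $\bar\lambda+\rho$ is regular dominant and $\Omega$ has no higher cohomology.
The Borel--Weil theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} (1)]
Each segment of a route moves in the direction opposite to an outward vector, by Lemma \ref{lem: sections} (1).
By \eqref{eq: sides} and Proposition \ref{prop: jump},
\[
[\Omega_\gamma]=[\Omega_{\delta_{\mathrm{last}}}]+\sum_\delta\ \sum_{\gamma'\in\jmp(\delta)}[\Omega_{\gamma'}],
\]
where $\delta$ runs over the points of the route after the initial one.
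Apply $\chi$, and use Lemma \ref{lem: final} and induction on $\dim O$.
By Corollary \ref{cor: span} (1), $\chi(\Omega_\gamma)=H^0(X,\Omega_\gamma)$.
\end{proof}

\section{Expansion of the partition function}\label{sect: atoms}
\subsection{Dual sheaves}
For $\gamma=(O,\eta,0)$, put $\Delta=\dv(-\eta)$ and
\[
\cS_\gamma=[Rf_*L_{-\eta}(-\lceil\Delta\rceil)].
\]
If $\mathbb D$ denotes Grothendieck duality, then $\cS_\gamma=(-1)^{\dim O}\mathbb D[\Omega_\gamma\otimes L_{-\rho}]$.

\begin{lem}\label{lem: dual ref}
We have $D_i\cS_\gamma=\sum_{\delta\in\rf_i^*(\gamma)}\cS_\delta$.
\end{lem}

\begin{proof}
By \eqref{eq: Y}, $L_{-\rho}(D_i-1)L_\rho=L_{-\alpha_i}D_i$.
Since $\pi_i^!=L_{-\alpha_i}\otimes\pi_i^*[1]$, we have $\mathbb D\circ L_{-\alpha_i}D_i=-D_i\circ\mathbb D$.
Now apply Proposition \ref{prop: rank one} with $\lambda=0$.
In cases (1) and (2) the dimension rises by one, which cancels the sign.
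Case (3) gives $\cS_\gamma$, case (4) does not occur, and case (5) gives $0$.
\end{proof}

We use Teleman's theorem in the following form \cite[(1.2), (2.6), (2.12), (2.13)]{Te}.
Let $g:V\to V'$ be an equivariant morphism of projective $K$-varieties with $V$ smooth, and let $L$ be an ample linearized line bundle on $V'$ with semistable locus $U$.
Then $H^*(V,g^*L)^K=H^*(g^{-1}(U),g^*L)^K$.

\begin{prop}\label{prop: invariants}
Let $\gamma=(O,\eta,0)$, and let $\zeta\in P$ be dominant.
The multiplicity of the trivial module in $\chi(\cS_\gamma\otimes L_\zeta)$ is $1$ if $\zeta\equiv\eta$ modulo $(1-\theta_O)P$, and is $0$ otherwise.
\end{prop}

\begin{proof}
We have $2\eta=(1-\theta_O)\eta$.
Let $\tilde O\to O$ be the homogeneous cover, of degree one or two, defined by the kernel of $\eta$ on the stabilizer.
Let $V$ be an equivariant resolution of the normalization of $Z$ in $\tilde O$.
That normalization has rational singularities.
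So the direct image of $[\cO_V]$ is $\cS_\gamma$ if $\eta\equiv0$, and is $\cS_{(O,0,0)}+\cS_\gamma$ otherwise \cite[Section 3]{EV}.
It therefore suffices to show that $H^*(V,L_\zeta)^K$ is concentrated in degree zero and equals $H^0(\tilde O,L_\zeta)^K$.

Apply Teleman's theorem to $g:V\to X_J$, where $J=\{i\mid\zeta_i=0\}$.
If a point of an orbit $O'$ maps into $U$, then a power of $L_\zeta$ is equivariantly trivial on $O'$, so $\theta_{O'}\zeta=-\zeta$.
If $\theta_O\zeta\neq-\zeta$, then the open set $g^{-1}(U)$ misses the dense orbit, and both sides vanish.

If $\theta_O\zeta=-\zeta$, then Lemma \ref{lem: sections} (2) shows that $U$ is a single orbit $K/K'$ with $K'$ reductive, and that $\zeta$ has finite order on $K'$.
The fiber $F$ of $g$ is smooth and projective, and it has a dense $K'$-orbit.
Its components are therefore unirational, and $H^j(F,\cO)=0$ for $j>0$.
We have $H^j(g^{-1}(U),L_\zeta)^K=(H^j(F,\cO)\otimes\zeta)^{K'}$.
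Finally, an invariant section over $\tilde O$ is locally constant on $F\cap\tilde O$, so it extends to $g^{-1}(U)$.
\end{proof}

\subsection{Atoms}
We use the notation of Section \ref{subsect: seeds}.
Demazure characters and atoms now refer to $G_0$.
Let $\Phi_c^+$ and $\Phi_n^+$ be the sets of compact and of noncompact positive roots of $G_0$.

\begin{thm}\label{thm: atoms}
In the ring of formal series supported on $Q_0^+$, we have
\[
\prod_{\alpha\in\Phi_n^+}\frac1{1-e^\alpha}=\sum_{\zeta\in Q_0^+}n(\zeta)A_\zeta.
\]
\end{thm}

\begin{proof}
We may assume that $G=G_0$.
By triangularity, the left side $F$ has a unique expansion in the $A_\zeta$ with $\zeta\in Q_0^+$.
By Lemma \ref{lem: dual}, the coefficient of $A_\zeta$ is $(F,\kappa_{-\zeta})$, which is the constant term of $\kappa_{-\zeta}\prod_{\alpha\in\Phi_c^+}(1-e^\alpha)$.
By the Weyl character formula for $K$, this is the multiplicity of the trivial module in $\chi(\cO_{O_0}\otimes\kappa_{-\zeta})$.
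The projection formula moves the Demazure operators to the other factor:
\[
\chi(\cO_{O_0}\otimes\kappa_{-\zeta})=\chi\bigl(L_{(-\zeta)^+}\otimes D_{j_l}\cdots D_{j_1}\cS_{(O_0,0,0)}\bigr).
\]
By Lemma \ref{lem: dual ref} and Proposition \ref{prop: invariants}, the multiplicity is $n(\zeta)$.
\end{proof}

\section{Tempered representations}\label{sect: temp}
In this section, we prove Theorem \ref{thm: main} (2).
Fix a basic datum $(O,\eta)$ and a dominant weight $\mu$ of $K$.

\subsection{Parabolic induction}
By Lemma \ref{lem: extreme} (2), the weight $\nu=2(\rho-\theta_O\rho)=4(\rho-\rho_{I_O})$ is dominant, and $\nu_i=0$ exactly for $i\in I_O$.
Put $X^\circ=\pi_{I_O}^{-1}\pi_{I_O}(O)$.
By Lemma \ref{lem: sections} (2), $X^\circ$ is the nonvanishing locus of an invariant section of $L_\nu$, and it is projective over an affine orbit.
Hence
\[
\chi^\circ(\cF)=\sum_j(-1)^j[H^j(X^\circ,\cF):V^K(\mu)]
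\]
is a finite, additive function of $[\cF]$.
For $i\in I_O$, the projection formula gives
\begin{equation}\label{eq: adjoint}
\chi^\circ(\cF\otimes D_i\cF')=\chi^\circ(D_i\cF\otimes\cF').
\end{equation}

\begin{lem}\label{lem: limit}
Let $\gamma=(O',\eta',\lambda)$ be a parameter with $O'\subseteq X^\circ$ and $\lambda_i\geq0$ for all $i\in I_O$.
Then $\red(\gamma\otimes t\nu)[\mu]$ is defined for large $t$, is nondecreasing in $t$, and eventually equals $\chi^\circ(\Omega_\gamma)$.
\end{lem}

\begin{proof}
We have $H^j(X^\circ,\Omega_\gamma)=\varinjlim_tH^j(X,\Omega_{\gamma\otimes t\nu})$.
For large $t$, the weight $\lambda+t\nu$ is dominant, so the terms with $j>0$ vanish.
The maps on $H^0$ are injective, since $\Omega_\gamma$ is torsion-free on $\overline{O'}$ and $O'\subseteq X^\circ$.
Now use Theorem \ref{thm: main} (1) and the finiteness of $\chi^\circ(\Omega_\gamma)$.
\end{proof}

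\subsection{Completion of the proof}
Put $\Omega_0=\Omega_{(O,0,0)}$.
Since $O$ is closed in $X^\circ$, the restriction of $\Omega_0$ to $X^\circ$ is $\omega_O\otimes L_\rho$.
The weights of $N_O$ are the roots in $\Phi_n^+$.
So \eqref{eq: St} reads
\[
[\St(O,\eta):V^K(\mu)]=\chi^\circ\Bigl(\Omega_0\otimes e^\eta\prod_{\alpha\in\Phi_n^+}\frac1{1-e^\alpha}\Bigr).
\]
This sum is finite.
Indeed, $O$ is induced from a closed orbit of the Levi subgroup, and $V^K(\mu)$ has finitely many $T^{\theta_O}$-weights.
By Bott's theorem, $\chi^\circ(\Omega_0\otimes e^{\eta+\beta})=0$ for all but finitely many $\beta\in Q_0^+$.
So Theorem \ref{thm: atoms} gives the finite sum
\begin{equation}\label{eq: last}
[\St(O,\eta):V^K(\mu)]=\sum_{\zeta\in Q_0^+}n(\zeta)\,\chi^\circ(\Omega_0\otimes e^\eta A_\zeta).
\end{equation}

Fix $\zeta$.
The reflections $s_j$ with $j\in\Sigma$ commute with each other and fix $\eta$.
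Hence $e^\eta A_\zeta=\prod_{j\in\Sigma_\zeta}(D_j-1)(e^\eta A_{\zeta'})$.
We have $\zeta'_j\geq0$ for all $j\in\Sigma$, so Lemma \ref{lem: atom to key} for $G_0$ gives
\[
e^\eta A_\zeta=\sum_C\ \prod_{j\in\Sigma_\zeta}(D_j-1)\,D_{i_1}\cdots D_{i_k}e^{\xi(C)^+},
\]
with $C$ and $(i_1,\dots,i_k)$ as in (S3).
By \eqref{eq: adjoint}, the term of $C$ contributes
\[
\chi^\circ\Bigl(L_{\xi(C)^+}\otimes D_{i_k}\cdots D_{i_1}\prod_{j\in\Sigma_\zeta}(D_j-1)[\Omega_0]\Bigr)
\]
to $\chi^\circ(\Omega_0\otimes e^\eta A_\zeta)$.
All the parameters to which these operators are applied have $\lambda=0$.
By Proposition \ref{prop: rank one} (2), the product over $\Sigma_\zeta$ turns $[\Omega_0]$ into the sum of the $[\Omega_\gamma]$ over $\Gamma_\zeta$.
By Corollary \ref{cor: ref}, each $D_i$ then acts as $\rf_i$.
Thus \eqref{eq: last} becomes
\[
[\St(O,\eta):V^K(\mu)]=\sum_{\gamma\in\Seed(O,\eta)}\chi^\circ(\Omega_\gamma).
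\]
Only indices in $I_O$ were used, so every seed satisfies the hypotheses of Lemma \ref{lem: limit}.
That lemma identifies each term with the limit in the statement.
The terms are nonnegative integers with finite sum, so almost all of them vanish.
This completes the proof of Theorem \ref{thm: main}. \qed

\end{document}
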